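\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\PrePer}{\operatorname{PrePer}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\cond}{\operatorname{cond}}
\newcommand{\disc}{\operatorname{disc}}
\newcommand{\hhat}{\hat h}
\newcommand{\calE}{{\mathcal E}}
\newcommand{\calF}{{\mathcal F}}

\newtheorem{theorem}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}
\theoremstyle{definition}
\newtheorem{conj}{Conjecture}

\begin{document}

\title[Preperiodic Points and the $abc$ Conjecture]{Preperiodic Points of Quadratic Polynomials\\ and the $abc$ Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the $abc$ conjecture implies a uniform bound for the number of rational preperiodic points of $z^2+c$, and that it implies Poonen's classification of these points for all but finitely many $c\in\Q$.
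Any $abc$ exponent below $17/16$ suffices.
Uniform boundedness had previously been deduced from a higher-dimensional generalization of the $abc$ conjecture.
From the $abc$ conjecture for algebraic numbers of bounded degree we obtain the Morton--Silverman conjecture for quadratic polynomials, with a bound depending only on the degree of the field, as well as Silverman's lower bound for their canonical heights.
The proofs rest on two unconditional results: a long orbit of small height contains an exceptional $abc$ triple, and it generates a field of small discriminant.
\end{abstract}

\maketitle

\section{Introduction}
\label{intro}

Fix a number field $K$ and a quadratic polynomial $f\in K[z]$, and write $f^j$ for the $j$-th iterate of $f$.
Call $x\in\PP^1(K)$ {\em preperiodic} when its orbit is finite.
Joining each such $x$ to $f(x)$ gives a directed graph $\PrePer(f,K)$, which is finite by a theorem of Northcott.
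An affine change of variable over $K$ brings $f$ to the form $z^2+c$.
For this family, the conjecture of Morton and Silverman~\cite{MS} reads as follows.

\begin{conj}
\label{ubc}
The number $\#\PrePer(z^2+c,K)$, for $c\in K$, is bounded in terms of $[K:\Q]$ alone.
\end{conj}

Over $\Q$, Flynn, Poonen and Schaefer~\cite{FPS} made a sharper prediction.

\begin{conj}
\label{fps}
For $c\in\Q$, every rational cycle of $z^2+c$ has length at most~$3$.
\end{conj}

Poonen~\cite{poonen} proved that for each $c$ satisfying Conjecture~\ref{fps}, the graph $\PrePer(z^2+c,\Q)$ belongs to a list of twelve and has at most $9$ vertices.
Cycles of length $4$ and $5$ were excluded in~\cite{morton4} and~\cite{FPS}, and Stoll~\cite{stoll} excluded length~$6$ under standard conjectures on an $L$-function.
The known general bounds depend on $c$.
For instance, Benedetto~\cite{benedetto} obtains $O(s\log s)$ preperiodic points when there are $s$ places of bad reduction.
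Zhang~\cite{zhang} has recently proved uniform boundedness for $z^d+c$ over any fixed number field when $d\ge4$.
His argument works modulo $(d-1)$-th powers and does not apply to $d=2$.

It is natural to ask whether the quadratic case at least follows from the conjecture of Masser and Oesterl\'e.

\begin{conj}[$abc$]
\label{abc}
For every $\theta>1$, coprime positive integers $a,b$ satisfy $a+b\ll_\theta\prod_{p\mid ab(a+b)}p^{\theta}$.
\end{conj}

Looper~\cite{looper1} showed that the $abc$ conjecture for $K$ gives uniform boundedness over $K$ for $z^d+c$ with $d\ge5$.
For smaller $d$, and later for all polynomials~\cite{looper2}, she used instead the ``$abcd$ conjecture.''
This is a case of Vojta's conjecture on varieties of higher dimension, concerning sums of many terms.

We show here that three terms are enough for quadratic polynomials.
If the inequality of Conjecture~\ref{abc} holds for a single $\theta<17/16$, then Conjecture~\ref{fps} and Poonen's classification hold for all but finitely many $c\in\Q$.
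The same inequality for algebraic numbers of degree at most $D$ gives Conjecture~\ref{ubc} for all fields of degree at most $D$ at once, whereas the bounds in~\cite{looper1,looper2} depend on the field.
It also gives, for this family, the lower bound for canonical heights conjectured by Silverman~\cite[Conjecture~4.98]{silverman}.

We follow Looper's strategy, which builds on Benedetto's use of the product formula.
A large set of preperiodic points is nearly equidistributed at most bad places, and so the difference of two typical points is composed almost entirely of bad primes.
Hence the cross-ratio of four typical points has logarithmic conductor at most about $W=h(c)/2$.
For four independently chosen points, however, the mean height of the cross-ratio is $\frac{20}{21}W$, which does not contradict $abc$.
Our main observation is that dependent points can do better: the cross-ratio of
	$$x,\quad -f(x),\quad f^2(x),\quad -f^3(x)$$
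has mean height $\frac{17}{16}W$.
To vary the field we must also control the discriminant, which appears in the $abc$ inequality.
We show by an interpolation determinant that its logarithm is negligible compared with $W$.

These two estimates are unconditional, but the uniform bounds drawn from them are not.
We do not prove Conjecture~\ref{ubc} outright.
Even assuming $abc$, we do not show that the finite set of exceptions to Conjecture~\ref{fps} is empty.

\section{Uniform Bounds}
\label{bounds}

For a place $v$ of a number field $K$, let $|\cdot|_v$ extend the usual real or $p$-adic absolute value on $\Q$, and put $n_v=[K_v:\Q_v]/[K:\Q]$.
The height of $u\in K$ is $h(u)=\sum_v n_v\log^+|u|_v$.
If $v$ is finite with uniformizer $\pi_v$, put $\lambda_v=-\log|\pi_v|_v$.
For $u\in K\setminus\{0,1\}$ define
	$$\cond_K(u)=\sum n_v\lambda_v, \qquad d_K=\frac{\log|\disc K|}{[K:\Q]},$$
where the sum is over the finite $v$ at which $u$ reduces to $0$, $1$ or $\infty$.

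Let $\calF$ be a set of number fields of bounded degree, closed under taking subfields.
We say that {\em $abc$ holds for $\calF$ with exponent $\theta$} if there is a constant $C_0$ such that
\begin{equation}
\label{abcF}
	h(u)\le\theta\bigl(\cond_K(u)+d_K\bigr)+C_0
	\qquad (K\in\calF,\ u\in K\setminus\{0,1\}).
\end{equation}
This is conjectured for all $\calF$ and all $\theta>1$; see~\cite{vojta}.
For $\calF=\{\Q\}$ it is Conjecture~\ref{abc}.
When $\calF$ consists of the subfields of one field $K$, it is the usual $abc$ conjecture for $K$, since enlarging the field does not increase the conductor.

Throughout, $f(z)=z^2+c$ and $x_j=f^j(x)$.
We write $\hhat(x)=\lim 2^{-j}h(x_j)$ for the canonical height~\cite{CS}.

\begin{theorem}
\label{main}
Suppose that $abc$ holds for $\calF$ with some exponent $\theta<17/16$.
Then there are constants $B$ and $\kappa>0$ such that, for all $K\in\calF$ and $c\in K$,
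\begin{enumerate}
\item $\#\PrePer(z^2+c,K)\le B$;
\item $\hhat(x)\ge\kappa\max\{1,h(c)\}$ for every $x\in K$ that is not preperiodic.
\end{enumerate}
\end{theorem}

\begin{cor}
\label{overQ}
Suppose that the inequality of Conjecture~\ref{abc} holds for some $\theta<17/16$.
Then only finitely many $c\in\Q$ admit a rational cycle of length greater than~$3$.
For every other $c$, the graph $\PrePer(z^2+c,\Q)$ is on Poonen's list and has at most $9$ vertices.
\end{cor}

The next two theorems involve no conjecture.

\begin{theorem}
\label{triple}
For every $\eta>0$ there are effectively computable $M$ and $C$ with the following property.
Let $K$ be a number field, let $1\le\theta\le2$, and let $c,x\in K$ be such that $x_0,\dots,x_M$ are distinct.
Then for some $j\le M-4$ the number
	$$u_j=\frac{(x_j+x_{j+1})(x_{j+2}+x_{j+3})}{(x_j+x_{j+3})(x_{j+1}+x_{j+2})}$$
lies in $K\setminus\{0,1\}$ and satisfies
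	$$h(u_j)-\theta\cond_K(u_j)\ge\Bigl(\frac{17}{16}-\theta-\eta\Bigr)\frac{h(c)}2-C\bigl(1+\hhat(x)\bigr).$$
\end{theorem}

\begin{theorem}
\label{discriminant}
For every $D\ge1$ and $\eta>0$ there are effectively computable $M$ and $C$ with the following property.
Let $K=\Q(c,x)$ be a number field of degree at most $D$.
Suppose that $h(c)>\log2$, that $x_0,\dots,x_M$ are distinct, and that $\Q(c,x_M)=K$.
Then
	$$d_K\le\eta\,h(c)+C\bigl(1+\hhat(x)\bigr).$$
\end{theorem}

We prove them in Sections~\ref{crossratio} and~\ref{fields}.
First we deduce the conditional statements.

\begin{proof}[Proof of Theorem~\ref{main}]
We may assume $\theta\ge1$.
Let $D$ bound the degrees of the fields in $\calF$, put $\eta=(17/16-\theta)/10$, and take $M$ large enough for both Theorem~\ref{triple} and Theorem~\ref{discriminant}.

Suppose that $h(c)>\log 2$, and that $x\in K$ has $x_0,\dots,x_{DM}$ distinct.
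The fields $\Q(c,x_{iM})$ for $0\le i\le D$ form a decreasing chain, so two consecutive ones are equal, say $K'=\Q(c,x_{iM})=\Q(c,x_{(i+1)M})$.
Apply both theorems to the point $x_{iM}$ and the field $K'\in\calF$.
Since $\hhat(x_{iM})\le2^{DM}\hhat(x)$, we get $u\in K'\setminus\{0,1\}$ with
	$$h(u)-\theta\bigl(\cond_{K'}(u)+d_{K'}\bigr)\ge\eta\,h(c)-C_1\bigl(1+\hhat(x)\bigr).$$
By~\eqref{abcF} it follows that $h(c)\le C_2(1+\hhat(x))$, where $C_2\ge1$ depends only on $D$, $\theta$ and $C_0$.

Now let $h(c)>2C_2$.
A point that is not preperiodic then has $\hhat(x)\ge h(c)/(2C_2)$.
A finite preperiodic point has $\hhat(x)=0$, so it must be a root of one of the polynomials $f^a-f^b$ with $0\le b<a\le DM$.
This gives (1) and~(2) for such $c$.

Only finitely many $c$ of degree at most $D$ have $h(c)\le2C_2$.
For each of them $\hhat-h$ is bounded, so only finitely many $x$ of degree at most $D$ have $\hhat(x)\le1$.
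As $\hhat$ vanishes exactly at the preperiodic points, we can adjust $B$ and $\kappa$ to cover these $c$ too.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{overQ}]
By Theorem~\ref{main}, rational cycles have length at most $B$.
For each $n\ge4$, the pairs $(c,x)$ with $x$ of exact period $n$ lie on a geometrically irreducible curve of genus at least~$2$ \cite{bousch,morton}.
This curve has finitely many rational points by Faltings's theorem~\cite{faltings}.
Taking $4\le n\le B$ gives the first assertion.
The second follows from \cite[Theorems~1--3]{poonen}, which describe unconditionally the rational points whose orbits enter a cycle of length at most~$3$.
\end{proof}

\section{Itineraries}
\label{itineraries}

Fix a number field $K$ and $c,x\in K$ with $x_0,\dots,x_M$ distinct.
From now on, implied constants are effective and depend only on $M$ and $\eta$, and in Section~\ref{fields} also on $D$.
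Put
	$$W=h(c)/2,\qquad \calE=1+\hhat(x),\qquad w_v=\tfrac12\log^+|c|_v,$$
so that $W=\sum n_vw_v$.
Let $\delta_v=1$ if $v\mid2$ or $v\mid\infty$, and let $\delta_v=0$ otherwise.
Then $\sum n_v\delta_v=2$.

The functions $G_v(z)=\lim 2^{-j}\log^+|f^j(z)|_v$ satisfy $G_v\circ f=2G_v$ and $\sum n_vG_v=\hhat$.
If $v$ is finite and $|z|_v>e^{w_v}$, then $G_v(z)=\log|z|_v$.
If $v$ is infinite and $|z|_v>2e^{w_v}$, then $|f(z)|_v\ge|z|_v^2/2\ge|z|_v$, and iteration gives $G_v(z)\ge\log(|z|_v/2)$.
Setting $\omega_v=\max\{w_v,G_v(x_M)\}$, we therefore have for $j\le M$
\begin{equation}
\label{size}
	\log^+|x_j|_v\le
	\begin{cases}
	\omega_v & \text{if $v$ is finite,}\\
	\omega_v+\log2 & \text{if $v$ is infinite.}
	\end{cases}
\end{equation}

Call $v$ {\em good} if it is finite and $\omega_v=0$.
At such a place $c$ and all $x_j$ are integral.
Call $v$ {\em large} if $w_v>G_v(x_M)+\delta_v\log8$, and let $S$ be the set of large places.
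Call the remaining places {\em negligible}.
They satisfy $\omega_v\le G_v(x_M)+\delta_v\log8$, so
\begin{equation}
\label{negligible}
	\sum_{v\text{ negligible}}n_v\omega_v=O(\calE),\qquad
	\sum_{v\in S}n_vw_v=W+O(\calE).
\end{equation}
At a finite negligible place, $c$ or $x_M$ is not integral.
Hence $\lambda_v\le2\omega_v$ there, and
\begin{equation}
\label{negligible2}
	\sum_{v\text{ finite, negligible}}n_v\lambda_v=O(\calE).
\end{equation}

Let $v\in S$, and choose $\alpha\in\overline K_v$ with $\alpha^2=-c$, so that $\log|\alpha|_v=w_v=\omega_v$.
Let $z=\pm x_j$ with $j<M$.
In the factorization $f(z)=(z-\alpha)(z+\alpha)$, the larger factor has absolute value at least $|\alpha|_v$ if $v$ is infinite, and at least $|2\alpha|_v$ if $v$ is finite.
By~\eqref{size} there is thus a sign $\epsilon(z)$ with
\begin{equation}
\label{sign}
	|z-\epsilon(z)\alpha|_v\le2^{\delta_v}.
\end{equation}
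It is unique because $|\alpha|_v>8^{\delta_v}$.
For finite $v$, \eqref{sign} also shows that $|x|_v=|\alpha|_v$.
Since $x\in K$, this gives
\begin{equation}
\label{even}
	\lambda_v\le w_v\qquad(v\in S\text{ finite}).
\end{equation}

For $z=\pm x_j$ with $j\le M-m$, the {\em itinerary of length $m$} of $z$ at $v$ is the word
	$$I_{v,m}(z)=\bigl(\epsilon(z),\epsilon(f(z)),\dots,\epsilon(f^{m-1}(z))\bigr)\in\{\pm1\}^m.$$
Replacing $z$ by $-z$ changes the first letter and no other.

\begin{prop}
\label{distance}
Let $v\in S$, let $z,z'\in\{\pm x_j:j\le M-m\}$, and let $\ell\le m$ be the length of the longest common prefix of $I_{v,m}(z)$ and $I_{v,m}(z')$.
Then
	$$\log|z-z'|_v\le(1-\ell)w_v+O(\delta_v).$$
If $\ell<m$, then $\log|z-z'|_v=(1-\ell)w_v+O(\delta_v)$.
\end{prop}

\begin{proof}
By~\eqref{sign}, points $y,y'$ with opposite signs satisfy $\log|y-y'|_v=w_v+O(\delta_v)$.
So points with equal signs satisfy $\log|y+y'|_v=w_v+O(\delta_v)$.
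Now use
	$$f^\ell(z)-f^\ell(z')=(z-z')\prod_{i=0}^{\ell-1}\bigl(f^i(z)+f^i(z')\bigr).$$
The logarithmic absolute value of the left side is at most $w_v+O(\delta_v)$ by~\eqref{size}.
When $\ell<m$, the left side is a difference of points with opposite signs.
\end{proof}

The next proposition says that, on average over $S$, the itineraries of the $x_j$ are nearly uniformly distributed.
It is a version of the equidistribution used in~\cite{benedetto} and~\cite{looper1}.

\begin{prop}
\label{equidistribution}
Let $m\ge1$ and $\eta>0$.
Choose $k\ge m$ with $2^{m-k}(k+1)\le\eta^2$, put $N=2^k$, and suppose $M\ge N+k$.
If $\varphi:\{\pm1\}^m\to[-1,1]$ has mean value $\overline\varphi$, then
	$$\frac1N\sum_{j=0}^{N-1}\sum_{v\in S}n_vw_v\,\varphi\bigl(I_{v,m}(x_j)\bigr)\ge(\overline\varphi-\eta)W-O(\calE).$$
\end{prop}

\begin{proof}
For $v\in S$ and a word $I$ of length $i\le k$, let $\mu_v(I)$ be the proportion of $j<N$ with $I_{v,i}(x_j)=I$.
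Put
	$$V_{v,i}=\sum_{I\in\{\pm1\}^i}\bigl(\mu_v(I)-2^{-i}\bigr)^2=\sum_{I\in\{\pm1\}^i}\mu_v(I)^2-2^{-i}.$$
Let $\ell_{jj'}$ be the length of the longest common prefix of $I_{v,k}(x_j)$ and $I_{v,k}(x_{j'})$.
Summing over ordered pairs of distinct indices below $N$, we find
	$$\sum_{j\ne j'}\ell_{jj'}=N^2\sum_{i=1}^k\bigl(2^{-i}+V_{v,i}\bigr)-Nk\ge N^2-N(k+1)+N^2V_{v,m}.$$
So by Proposition~\ref{distance}, the nonzero number $\Pi=\prod_{j\ne j'}(x_j-x_{j'})$ satisfies
	$$\log|\Pi|_v\le\bigl(N(k+1)-N^2V_{v,m}\bigr)w_v+O(\delta_v)\qquad(v\in S).$$
At good places $|\Pi|_v\le1$, and at negligible places $\log|\Pi|_v\le N^2\omega_v+O(\delta_v)$.
The product formula and~\eqref{negligible} give
	$$\sum_{v\in S}n_vw_v\,2^mV_{v,m}\le\eta^2W+O(\calE).$$
The average of $\varphi$ with respect to $\mu_v$ differs from $\overline\varphi$ by at most $(2^mV_{v,m})^{1/2}$.
By the Cauchy--Schwarz inequality,
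	$$\sum_{v\in S}n_vw_v(2^mV_{v,m})^{1/2}\le\bigl(\eta^2W^2+O(\calE W)\bigr)^{1/2}\le\eta W+O(\calE).$$
The result now follows from~\eqref{negligible}.
\end{proof}

\section{The Cross-Ratio}
\label{crossratio}

In this section we prove Theorem~\ref{triple}.
By Propositions~\ref{distance} and~\ref{equidistribution}, the average height of $u_j$ is governed by a calculation with random signs, which we do first.

Let $\epsilon_0,\epsilon_1,\dots$ be independent uniform signs.
For $p<q$, let $\ell^{\pm}_{pq}$ be the length of the longest common prefix of
	$$(\epsilon_p,\epsilon_{p+1},\epsilon_{p+2},\dots)\quad\text{and}\quad(\mp\epsilon_q,\epsilon_{q+1},\epsilon_{q+2},\dots).$$
This is the length that controls $x_{j+p}\pm x_{j+q}$.
Each successive comparison involves a sign that has not appeared before.
Hence $\ell^\pm_{pq}\ge i$ with probability $2^{-i}$, and $\ell^\pm_{pq}$ has mean~$1$.
Put
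	$$a=\ell^+_{01}+\ell^+_{23},\qquad b=\ell^+_{03}+\ell^+_{12}.$$

\begin{prop}
\label{mean}
The mean of $\max\{b-a,0\}$ is $17/16$.
\end{prop}

\begin{proof}
Let $t_i=0$ if $\epsilon_i=\epsilon_{i+1}$, and $t_i=1$ otherwise.
The $t_i$ are independent uniform bits.
Let $s$ be the number of consecutive zeros at the start of $t_3,t_4,\dots$.
Let $r$ be the number of consecutive indices $i=1,2,\dots$ for which $t_i+t_{i+1}+t_{i+2}$ is even.
Given $t_0,t_1,t_2$, each of $r$ and $s$ is at least $i$ with probability $2^{-i}$.

If $t_p=0$ then $\ell^+_{p,p+1}=0$.
If $t_p=1$, then $\ell^+_{p,p+1}$ is one more than the number of consecutive zeros at the start of $t_{p+1},t_{p+2},\dots$.
Also $\ell^+_{03}$ is $0$ or $1+r$ according as $t_0+t_1+t_2$ is even or odd.
This gives the values of $a$ and $b$ below.
The last column is the conditional mean of $\max\{b-a,0\}$.
$$
\begin{array}{|c|c|c|c|}
\hline
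t_0t_1t_2 & a & b & \text{mean}\\ \hline\hline
000 & 0   & 0     & 0\\
001 & 1+s & 1+r   & 1\\
010 & 0   & 3+r+s & 5\\
011 & 1+s & 1     & 0\\
100 & 3+s & 1+r   & 0\\
101 & 3+s & 0     & 0\\
110 & 1   & 2+s   & 2\\
111 & 2+s & 2+r   & 1/2\\ \hline
\end{array}
$$
Three rows need comment.
In row $100$ we have $r=s$.
In row $001$, $t_3=0$ forces $r=0$ and $t_3=1$ forces $s=0$, so $\max\{r-s,0\}=r$.
In row $111$, either $t_3=1$ and $r=s=0$; or $t_3t_4=00$, $r=1$ and $s\ge2$; or $t_3t_4=01$, $r\ge2$ and $s=1$.
There $\max\{r-s,0\}=\max\{r-1,0\}$, which has mean $1/2$.
The average of the last column is $17/16$.
\end{proof}

For comparison, suppose that the four sequences were independent.
Then $\min\{a,b\}$ would count, over all $i\ge1$, two when all four prefixes of length $i$ agree and one when exactly three do.
Its mean would be $\sum_i(4\cdot4^{-i}-2\cdot8^{-i})=22/21$.
This gives the value $2-22/21=20/21$ mentioned in the introduction.

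\begin{proof}[Proof of Theorem~\ref{triple}]
For $m\ge1$, define two functions of $\epsilon_0,\dots,\epsilon_{m+2}$.
Let $\psi_m=\max\{b-a,0\}$ if the four lengths occurring in $a$ and $b$ are all less than $m$, and let $\psi_m=0$ otherwise.
Let
	$$\chi_m=\sum_\ell\bigl(1-\min\{\ell,m\}\bigr),$$
where $\ell$ runs through those four lengths together with $\ell^-_{02}$ and $\ell^-_{13}$.
The mean of $\chi_m$ is $6\cdot2^{-m}$.
The mean of $\psi_m$ tends to $17/16$, by Proposition~\ref{mean} and monotone convergence.
Fix $m$, depending only on $\eta$, such that $\psi_m-2\chi_m$ has mean at least $17/16-\eta/2$.
Then the function
	$$\varphi=\psi_m-\theta(1+\chi_m)$$
has mean at least $17/16-\theta-\eta/2$, and $|\varphi|\le16m$.
Choose $k$ and $N$ as in Proposition~\ref{equidistribution}, with $m+3$ and $\eta/(32m)$ in place of $m$ and $\eta$.
Put $M=N+k$.

Let $j<N$, and let $A$ and $B$ be the numerator and denominator displayed in the definition of $u_j$.
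Then
	$$A-B=(x_j-x_{j+2})(x_{j+3}-x_{j+1}).$$
A relation $x_p=\pm x_q$ implies $x_{p+1}=x_{q+1}$.
So $P=AB(A-B)$ is nonzero, and $u_j\in K\setminus\{0,1\}$.
For $v\in S$, write $I_v=I_{v,m+3}(x_j)$.
Proposition~\ref{distance}, applied to the six factors of $P$, gives
\begin{align}
	\log^+|u_j|_v&\ge\psi_m(I_v)\,w_v-O(\delta_v),\label{lower}\\
	\log|P|_v&\le\chi_m(I_v)\,w_v+O(\delta_v).\label{upper}
\end{align}

We now bound the conductor of $u_j$.
The places in $S$ contribute at most $\sum_{v\in S}n_vw_v$ by~\eqref{even}.
The negligible places contribute $O(\calE)$ by~\eqref{negligible2}.
At a good place $A$ and $B$ are integral, so the place contributes only if $|P|_v<1$, and then $\lambda_v\le-\log|P|_v$.
By the product formula, \eqref{size}, \eqref{negligible} and~\eqref{upper}, the good places therefore contribute at most
	$$\sum_{v\text{ not good}}n_v\log|P|_v\le\sum_{v\in S}n_vw_v\,\chi_m(I_v)+O(\calE).$$
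Together with~\eqref{lower}, this yields
	$$h(u_j)-\theta\cond_K(u_j)\ge\sum_{v\in S}n_vw_v\,\varphi\bigl(I_{v,m+3}(x_j)\bigr)-O(\calE).$$
By Proposition~\ref{equidistribution} applied to $\varphi/(16m)$, the average of the right side over $j<N$ is at least $(17/16-\theta-\eta)W-O(\calE)$.
Some $j$ does at least as well as the average.
\end{proof}

Theorem~\ref{main} for a single field, and with it Corollary~\ref{overQ}, needs nothing further, since $d_K$ is then bounded.

\section{The Discriminant of the Field of Definition}
\label{fields}

It remains to prove Theorem~\ref{discriminant}.
If $\sigma$ lies in the inertia group of a good place, then the points $(x_j,\sigma x_j)$ all reduce to the diagonal.
This makes an interpolation determinant highly divisible, as in the method of Bombieri--Pila~\cite{BP} and Heath-Brown~\cite{HB}.
To see that the determinant is nonzero, we need to know the periodic curves of a product of two quadratic polynomials.
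The general theory of such curves is due to Medvedev and Scanlon~\cite{MedSc}.
We give a direct proof in the case we need.

\begin{prop}
\label{curves}
Let $f=z^2+c$ and $g=z^2+c'$ be complex polynomials, neither of which has $0$ as a preperiodic point.
Let $\Gamma\subset\C^2$ be an irreducible curve, neither horizontal nor vertical, that is periodic under $(f,g)$.
Then $c=c'$, and $\Gamma$ has equation $Y=f^a(X)$ or $X=f^a(Y)$ for some $a\ge0$.
\end{prop}

\begin{proof}
Let $r$ be the period of $\Gamma$.
The function field $\C(X,Y)$ of $\Gamma$ has an endomorphism $\tau$ with $\tau X=f^r(X)$ and $\tau Y=g^r(Y)$.
The fields $\C(X,\tau^nY)$ form a decreasing chain of finite extensions of $\C(X)$, so they equal one field $L$ for all large $n$.
Then $L$ is the compositum of $\C(X)$ and $\tau L$, and $[\tau L:\C(\tau X)]=[L:\C(X)]$.
Thus the cover of $\PP^1$ defined by $L/\C(X)$ is its own pull-back along $f^r$.

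Let $V\subset\C$ be the set of finite branch values of this cover.
Then $f^r(V)\subset V$, and every point of $f^{-r}(V)$ that is not critical for $f^r$ lies in $V$.
The first property shows that $V$, and hence $f^{-r}(V)$, consists of preperiodic points.
No finite critical point of $f^r$ is preperiodic.
So $V$ contains the $2^r\,\#V$ points of $f^{-r}(V)$, and $V$ is empty.
Therefore $L=\C(X)$.

By this and the symmetric argument, for large $n$ there are rational functions $R$ and $R'$ with $\tau^nY=R(X)$ and $\tau^nX=R'(Y)$.
Applying $\tau$ to the first relation and $\tau^n$ to the second, we get
	$$R\circ f^r=g^r\circ R,\qquad R'\circ R=f^{2rn}.$$
The extension $\C(X)/\C(f^{2rn}(X))$ is totally ramified at $\infty$, so its monodromy group contains a transitive cyclic group.
It therefore has at most one intermediate field of each degree.
Hence $R=\gamma\circ f^b$ for some $b\ge0$ and some M\"obius transformation $\gamma$, and $\gamma\circ f^r=g^r\circ\gamma$.

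The only fixed critical point of $f^r$ or $g^r$ is $\infty$, so $\gamma$ is affine.
We have $f^r(z)=z^{2^r}+2^{r-1}cz^{2^r-2}+\cdots$.
Comparing the top three coefficients gives $\gamma(z)=\zeta z$ and $c'=\zeta^2c$.
The finite critical values of $f^r$ are the distinct numbers $f^i(0)$ for $1\le i\le r$, and exactly $2^{r-i}$ critical points lie over $f^i(0)$.
The same is true for $g$, so $\gamma(c)=c'$.
Since $c\ne0$, we conclude that $\zeta=1$ and $c=c'$.
Finally, $\Gamma$ equals its image under $(f^{rn},f^{rn})$, and this image is parametrized by $(f^{rn}(X),f^b(X))$.
\end{proof}

Now let $c$, $x$ and $K$ be as in Theorem~\ref{discriminant}, with $M$ still to be chosen.
Note that $\Q(c,x_j)=K$ for all $j\le M$.
Let $\widetilde K$ be the Galois closure of $K$, and let $\sigma\in\Gal(\widetilde K/\Q)$ be an element that is not the identity on $K$.
If $0$ were preperiodic for $f$, then $c$ would be an algebraic integer with all conjugates of modulus at most~$2$.
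As $h(c)>\log2$, Proposition~\ref{curves} applies to $f$ and $g=z^2+\sigma c$.

\begin{prop}
\label{nonvanishing}
Let $E\ge1$, put $M'=2E(8E^2+2E\cdot D!+2E+1)$, and suppose $M\ge M'$.
Then no nonzero polynomial of degree less than $E$ in each variable vanishes at all the points $p_j=(x_j,\sigma x_j)$ with $j\le M'$.
\end{prop}

\begin{proof}
Otherwise these points lie on a curve $Z$ of degree at most $2E$.
Some irreducible component $\Gamma_0$ of $Z$ contains at least $M'/(2E)$ of them.
Let $\Gamma_i$ be the image of $\Gamma_0$ under $(f^i,g^i)$.
Since $(f,g)$ sends $p_j$ to $p_{j+1}$, each $\Gamma_i$ with $i\le2E$ contains more than $8E^2+2E\cdot D!$ of the points.

The map $(f,g)$ extends to an endomorphism of $\PP^2$ of degree~$2$.
So if $i<2E$ and $\Gamma_i\subset Z$, then $\deg\Gamma_{i+1}\le4E$, and B\'ezout's theorem forces $\Gamma_{i+1}\subset Z$.
Thus $\Gamma_0,\dots,\Gamma_{2E}$ are all components of $Z$.
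Two of them coincide, so one of them, say $\Gamma$, is periodic.
It is neither horizontal nor vertical, because the $x_j$ are distinct.

The curve $\Gamma$ contains some $p_j$ with $j\le M'-2E\cdot D!$.
By Proposition~\ref{curves}, we have $\sigma c=c$ and $\sigma^{\pm1}x_j=f^a(x_j)$, where $2^a=\deg\Gamma\le2E$.
If $a=0$, then $\sigma$ is the identity on $\Q(c,x_j)=K$, contrary to its choice.
If $a>0$, we use that $\sigma$ commutes with $f$ and that $\sigma^{D!}=1$.
This gives $x_{j+aD!}=x_j$, although $x_0,\dots,x_M$ are distinct.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{discriminant}]
Let $k\ge4$ be an even integer, to be chosen in terms of $D$ and $\eta$.
Write $E=2^k=4q^2$, so that $q\ge2$ is an integer, and put $M=M'+k$.
We use the notation of Section~\ref{itineraries} for the places of $\widetilde K$.

For $0\le e<E$ with binary expansion $e=\sum_{i<k}e_i2^i$, put
	$$\phi_e(z)=\prod_{i<k}f^i(z)^{e_i}.$$
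This polynomial is monic of degree $e$; products of iterates are used in a similar way in~\cite{benedetto}.
By Proposition~\ref{nonvanishing} we can select $E^2$ indices $j\le M'$ such that the square matrix
	$$A=\Bigl(\phi_e(x_j)\,\sigma\bigl(\phi_{e'}(x_j)\bigr)\Bigr)_{j,\,(e,e')}$$
is nonsingular.
Let $\omega_v'$ be defined like $\omega_v$, with $\sigma c$ and $\sigma x$ in place of $c$ and $x$.
Then $\sum n_v\omega'_v=\sum n_v\omega_v\le W+O(\calE)$.
By~\eqref{size}, at every place we have
\begin{equation}
\label{trivial}
	\log|\det A|_v\le kE^2(\omega_v+\omega'_v)+O(\delta_v).
\end{equation}

Let $T_\sigma$ be the set of finite places $v\nmid2$ that are good or large and whose inertia group contains $\sigma$.
For $v\in T_\sigma$, the automorphism $\sigma$ preserves $|\cdot|_v$, so $\omega_v'=\omega_v$.
We claim that
\begin{equation}
\label{gain}
	\log|\det A|_v\le2kE^2\omega_v-\tfrac34qE^2\lambda_v\qquad(v\in T_\sigma).
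\end{equation}
It suffices to write $A=A_0+A_1$, where $A_0$ has rank at most $E^2/4$ and entries bounded by $\exp(2k\omega_v)$, while $A_1$ has entries bounded by $\exp(2k\omega_v-q\lambda_v)$.
Indeed, when $\det(A_0+A_1)$ is expanded by multilinearity, every nonzero term takes at least $3E^2/4$ of its columns from $A_1$.

\medskip

Suppose first that $v$ is good.
In each column, the entry in row $j$ is the value at $(X,T)=(x_j,\sigma x_j-x_j)$ of the polynomial $\phi_e(X)\,(\sigma\phi_{e'})(X+T)$.
This polynomial has $v$-integral coefficients and degree less than $2E$ in $X$.
Let $A_0$ collect the terms of degree less than $q$ in $T$.
Its rank is at most $2Eq\le E^2/4$.
Since $\sigma$ is in the inertia group, $|\sigma x_j-x_j|_v\le\exp(-\lambda_v)$.
The remaining terms therefore satisfy the required bound.

\medskip

Suppose next that $v$ is large, and put $\rho=|x|_v=\exp(\omega_v)$.
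Sort the rows into at most $E$ groups according to the itinerary $I_{v,k}(x_j)$.
In each group choose one of the points $x_j$ and call it $\xi$.
By Proposition~\ref{distance}, every $x_j$ in the group has the form
	$$x_j=\xi+x^{2-k}X_j\quad\text{with}\quad|X_j|_v\le\rho^{-1}.$$
If $z\in\overline K_v$ and $|z-\xi|_v\le\rho^{2-k}$, then induction on $i$ gives
	$$|f^i(z)-f^i(\xi)|_v\le\rho^{2-k+i}\le\rho\qquad(0\le i<k).$$
So $|\phi_e|_v\le\rho^k$ on this disc, and hence the coefficients of $\phi_e(\xi+x^{2-k}X)\in K[X]$ are bounded by $\rho^k$.
The same bounds hold after applying $\sigma$.
Each entry of $A$ thus has the form
	$$\sum_{a,b\ge0}\beta_{ab}\,X_j^a\,(\sigma X_j)^b,\qquad|\beta_{ab}|_v\le\rho^{2k},$$
where $\beta_{ab}$ depends only on the column and on the group of the row.
Let $A_0$ collect the terms with $a,b<q$.
Its rank is at most $Eq^2=E^2/4$.
The remaining terms are bounded by $\rho^{2k-q}$, which is enough by~\eqref{even}.
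This proves~\eqref{gain}.

\medskip

Inserting \eqref{trivial} and~\eqref{gain} in the product formula for $\det A$, we obtain
\begin{equation}
\label{inertia}
	\sum_{v\in T_\sigma}n_v\lambda_v\le\frac{3k}{q}\,W+O(\calE).
\end{equation}
Let $p$ be an odd prime that ramifies in $K$.
Then some place $v\mid p$ of $\widetilde K$ has in its inertia group an element $\sigma$ that is not the identity on $K$.
This place is negligible or belongs to $T_\sigma$, and $n_v\lambda_v\ge(\log p)/D!$.
Summing~\eqref{inertia} over the fewer than $D!$ choices of $\sigma$, and using~\eqref{negligible2}, we find
	$$\sum_{p\text{ ramified in }K}\log p\le\frac{3k\,(D!)^2}{q}\,W+O(\calE).$$

A prime $\mathfrak p$ of $K$ with ramification index $e$ occurs in the different with exponent at most $e-1+\operatorname{ord}_{\mathfrak p}(e)$.
So $d_K$ exceeds the last sum by at most $\log D!$.
Since $k/q=k\,2^{1-k/2}$ tends to $0$, we may choose $k$ so that $3k(D!)^2/q\le\eta$.
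This completes the proof.
\end{proof}

\end{document}
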